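\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\operatorname{\mathbb E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\UL}{\mathrm{UL}}
\newcommand{\UR}{\mathrm{UR}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dto}{\overset{(d)}{\longrightarrow}}

\title[The total number of components in meandric systems]
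{Central limit theorem for the total number of components in meandric systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60C05, 60F05}

\begin{document}

\begin{abstract}
We prove Kargin's conjecture that the number of components of a uniform
meandric system is asymptotically normal, with linear variance. We also obtain
a polynomial rate of convergence, Gaussian tail bounds, a local limit theorem,
and joint normality for a large class of weighted counts of components. The
main tool is a polynomial bound on the number of paths that cross a piece of
the system.
\end{abstract}

\maketitle

\section{Model and main results}

\subsection{Definitions and some notation}

A \emph{meandric system} of size $n$ is a pair of non-crossing perfect
matchings of $[2n]:=\{1,\dots,2n\}$, drawn as arcs above and below the
horizontal axis. There are $\Cat_n^2$ such pairs, where
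$\Cat_n=\frac1{n+1}\binom{2n}{n}$. The arcs form disjoint loops, the
\emph{components} of the system, and a system with one component is a
\emph{meander}. Throughout, $M_n$ is a uniformly random meandric system of size
$n$, and $X_n$ is its number of components.

The \emph{support} of a loop is the set $\{i_1<\dots<i_{2k}\}$ of its vertices;
all differences $i_{j+1}-i_j$ are odd. As in \cite{JT}, the \emph{shape} $S$ of
a loop is the loop up to translation, and its \emph{half-length} is
$\ell(S):=(i_{2k}-i_1+1)/2$. Relabelling $i_j$ as $j$ produces a meander
$\bar S$, which we call the \emph{type} of the loop. (In \cite{Kargin,FT} the
word ``shape'' is used for $\bar S$.)

Goulden, Nica and Puder \cite{GNP} and Kargin \cite{Kargin} showed that $\E X_n$
is of order $n$. Kargin also conjectured, from simulations, that
$(X_n-an)/(b\sqrt n)$ tends to a standard normal variable, with $a\approx0.23$
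and $b\approx0.42$. F\'eray and Th\'evenin \cite{FT} proved that $X_n/n$
converges in probability to a constant $\kappa\in[0.207,0.292]$. Janson and
Th\'evenin \cite{JT} proved a central limit theorem for the number of components
of one fixed shape. They asked for the same result for several shapes jointly,
for the components with support of size $2$, and for $X_n$. Lu \cite{Lu} recently
proved an analogue of the conjecture for seaweed meanders, which have a renewal
structure, and records the original conjecture as open.

We answer the three questions of \cite{JT}. Our first theorem contains Kargin's
conjecture.

\begin{theorem}\label{T1}
There are constants $\sigma,\eta>0$ such that
\begin{equation}\label{t1a}
\frac{X_n-\kappa n}{\sigma\sqrt n}\dto\cN(0,1),\qquad
\E X_n=\kappa n+O(n^{1/2-\eta}),\qquad \Var X_n=\sigma^2n+O(n^{1-\eta}).
\end{equation}
Moreover, uniformly in $k\in\mathbb Z$,
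\begin{equation}\label{t1b}
\P(X_n=k)=\frac1{\sigma\sqrt{2\pi n}}
\exp\Bigl(-\frac{(k-\kappa n)^2}{2\sigma^2n}\Bigr)+O(n^{-1/2-\eta}).
\end{equation}
\end{theorem}

By the bijection in \cite{GNP}, this also describes the distance between two
independent uniform non-crossing partitions of $[n]$ in the Hasse diagram, since
that distance is distributed as $n-X_n$.

The proof works for weighted counts of components.

\begin{definition}\label{Dadm}
A real function $f$ on the set of shapes is \emph{admissible} if
$f(S)=g(\bar S)+h(S)$, where $g$ is a bounded function on the set of meanders
and $h(S)=O(\ell(S)^{-\alpha})$ for some $\alpha>0$. We write $X_{f,n}$ for the
sum of $f$ over the components of $M_n$.
\end{definition}

The admissible functions form a vector space. It contains the constant $1$, the
indicator of a shape, the indicator of a half-length, and the indicator of an
arbitrary set of types. In particular it contains the indicator that the support
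has size $2$.

\begin{theorem}\label{Tmain}
Let $f$ be admissible and not identically zero. There are $\mu_f\in\mathbb R$
and $\sigma_f,\eta,c,C>0$ such that
$W_n:=(X_{f,n}-\mu_fn)/(\sigma_f\sqrt n)$ has the following properties, where
$\cN$ is a standard normal variable.
\begin{enumerate}
\item[(i)] $\sup_x|\P(W_n\le x)-\P(\cN\le x)|\le Cn^{-\eta}$ for all $n\ge1$.
\item[(ii)] $\P(|W_n|\ge x)\le Ce^{-cx^2}$ for all $n\ge1$ and $x\ge0$.
\item[(iii)] $\E W_n^p=\E\cN^p+O(n^{-\eta})$ for each fixed integer $p\ge1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Cmulti}
If $f_1,\dots,f_d$ are admissible and linearly independent, then the vector
$n^{-1/2}(X_{f_j,n}-\mu_{f_j}n)_{j\le d}$ converges in distribution to a centred
Gaussian vector with positive definite covariance matrix.
\end{corollary}

\subsection{The method}

We do not use the factorial moments of \cite{JT}. Instead we cut the system into
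dyadic pieces, as is classically done for the range of a random walk; see Le
Gall \cite{LeGall}. The obstacle is that a piece of length $m$ can have of the
order of $\sqrt m$ loops passing over its midpoint, which is also the order of the
fluctuations. We show that the number of these loops is a linear function of the
numbers of upper and lower arcs over the midpoint, up to an error
$O(m^{1/2-\gamma})$. The linear terms can then be removed, because the total
number of arcs in $M_n$ is not random.

The power saving comes from Proposition~\ref{Pkey}. The closest earlier result
that we know is the theorem of Borga, Gwynne and Park \cite{BGP} that the uniform
infinite half-plane meandric system has no infinite path. We need a quantitative
statement, and our proof does not use theirs. Section~\ref{Sfree} treats
independent random brackets, and Section~\ref{Sunif} passes to $M_n$.

\section{Preliminaries}

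\subsection{More notation}

Intervals are intervals of integers. The letters $c$ and $C$ denote positive
constants that depend at most on $f$ and may change from line to line. We write
$\|\cdot\|_2$ for the $L^2$ norm of a random variable.

A \emph{word} is a finite sequence $w$ of letters
$w_i=(w_i^+,w_i^-)\in\{-1,1\}^2$, indexed by an interval. Its length is $|w|$,
and $w_I$ is its restriction to a subinterval $I$. We read $1$ as an opening
bracket and $-1$ as a closing bracket. Matching brackets in $w^+$ are joined by
an upper arc, and those in $w^-$ by a lower arc. The arcs of $w_I$ are exactly
the arcs of $w$ with both endpoints in $I$. The \emph{pattern} of $w$ is its
collection of upper and lower arcs.

An unmatched bracket is called an \emph{end}. The ends are divided among four
\emph{sides}. The unmatched closing brackets of $w^+$ form the upper left side
$\UL$, its unmatched opening brackets form the upper right side $\UR$, and $w^-$
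gives two lower sides in the same way. Let $e_s(w)$ be the number of ends on side
$s$. Let $U^+(w)$ and $U^-(w)$ be the numbers of upper and lower ends, and put
\[
U:=U^++U^-,\qquad H^\pm(w):=\sum_iw_i^\pm,\qquad H:=(H^+,H^-).
\]
A word without ends is \emph{closed}; the closed words on $[2n]$ are the meandric
systems of size $n$. Every word is a subword of a closed word, so its loops have
shapes and types. A component of a word that is not a loop is a path with exactly
two ends, possibly on a single vertex. We call it a \emph{strand}.

For a concatenation $uv$, let $A^+(u,v)$ and $A^-(u,v)$ be the numbers of upper
and lower arcs joining $u$ to $v$. Then
\begin{equation}\label{UA}
U^\pm(uv)=U^\pm(u)+U^\pm(v)-2A^\pm(u,v),\qquad
A^\pm(u,v)\le\min\bigl(U^\pm(u),U^\pm(v)\bigr).
\end{equation}

Let $\xi=(\xi_i)_{i\in\mathbb Z}$ be independent uniform letters. We call a word
distributed as $\xi_{[m]}$ \emph{uniform}. Its law is invariant under exchanging
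upper and lower, and under the reflection that reverses the order and the signs
of the letters. These symmetries act transitively on the four sides. For the
simple random walk $H_t^+:=H^+(\xi_{[t]})$ we have
\begin{equation}\label{emin}
e_{\UL}(\xi_{[m]})=-\min_{0\le t\le m}H^+_t,\qquad
e_{\UR}(\xi_{[m]})=H^+_m-\min_{0\le t\le m}H^+_t.
\end{equation}
The usual tail bound for the maximum of the walk therefore gives
\begin{equation}\label{Utail}
\P\bigl(U(\xi_{[m]})\ge x\sqrt m\bigr)\le Ce^{-cx^2}\qquad(m\ge1,\ x\ge0).
\end{equation}

\subsection{The key tool: few strands join different sides}

Let $x_s(w)$ be the number of strands of $w$ with exactly one end on side $s$.
The other end of such a strand is on another side, so
\begin{equation}\label{triangle}
x_{\UL}(w)\le\sum_{s\ne\UL}x_s(w).
\end{equation}
Next, let $I_1,\dots,I_p$ be disjoint subintervals such that every $\UL$ end of
every $w_{I_a}$ is also an end of $w$. A strand of $w_{I_a}$ with both ends on
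$\UL$ is then a strand of $w$ with both ends on $\UL$. Since $e_{\UL}-x_{\UL}$ is
twice the number of such strands, we get
\begin{equation}\label{subadd}
x_{\UL}(w)\le\sum_ax_{\UL}(w_{I_a})+e_{\UL}(w)-\sum_ae_{\UL}(w_{I_a}).
\end{equation}

Let $\tau_j:=\min\{t\ge0:H_t^+=-j\}$. The word $\xi_{(\tau_i,\tau_j]}$ has $j-i$
ends on $\UL$, located at $\tau_{i+1},\dots,\tau_j$, and none on $\UR$. Put
\[
x(i,j):=x_{\UL}(\xi_{(\tau_i,\tau_j]}),\qquad
Z_k:=\max_{0\le i\le j\le k}x(i,j).
\]
Clearly $1\le Z_k\le k$ for $k\ge1$. The next result improves the upper bound by
a power of $k$.

\begin{proposition}\label{Pkey}
There is $\delta\in(0,\frac12]$ such that $\|Z_k\|_2\le Ck^{1-\delta}$ for all
$k\ge1$.
\end{proposition}

The reason is that, with positive probability, one side of a word is much longer
than the other three together. On this event \eqref{triangle} beats
\eqref{subadd}, and we gain a constant factor at each scale.

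\begin{proof}
Write $z_k:=\|Z_k\|_2$. Let $N$ be a large multiple of $6$, let $k\ge1$, and put
$L:=Nk$. By the strong Markov property, the variables
\[
Z^{(r)}:=\max_{(r-1)k\le i\le j\le rk}x(i,j),\qquad r\ge1,
\]
are independent copies of $Z_k$. Put $\Sigma(p,q):=\sum_{r=p+1}^qZ^{(r)}$. By
\eqref{subadd},
\begin{equation}\label{key1}
x(i,j)\le\Sigma(p,q)\qquad\text{if }pk\le i\le j\le qk.
\end{equation}

The word $w:=\xi_{(\tau_L,\tau_L+L^2]}$ is uniform of length $L^2$. Consider the
event
\[
G:=\bigl\{L\le e_{\UL}(w)\le2L,\ \text{ and }\ e_s(w)\le L/6
\text{ for all }s\ne\UL\bigr\}.
\]
By \eqref{emin} and Donsker's theorem, $\P(G)\ge p_0$ for an absolute constant
$p_0>0$ and all large $L$. Indeed, with strict inequalities the rescaled
conditions define a non-empty open set of planar paths, which has positive Wiener
measure.

If $e:=e_{\UL}(\xi_{[t]})\le L/6$, then \eqref{subadd} and \eqref{key1} give
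$x_{\UL}(\xi_{[t]})\le x(0,e)\le\Sigma(0,N/6)$. For each $s\ne\UL$, apply this to
the image of $w$ under a symmetry taking $s$ to $\UL$, continued by independent
letters. We obtain a variable $\Sigma_s$, distributed as $\Sigma(0,N/6)$, such
that $x_s(w)\le\Sigma_s$ on $G$. By \eqref{triangle},
\begin{equation}\label{key2}
x_{\UL}(w)\le\sum_{s\ne\UL}\Sigma_s\qquad\text{on }G.
\end{equation}

Now let $0\le i\le j\le4L$. We always have $x(i,j)\le\Sigma(0,4N)$. If $j\le3L$
then $x(i,j)\le\Sigma(0,3N)$, and if $i\ge L$ then $x(i,j)\le\Sigma(N,4N)$.
Suppose that $i<L$ and $j>3L$, and that $G$ holds. With $e:=e_{\UL}(w)$, we have
$\tau_L+L^2<\tau_{L+e+1}\le\tau_j$. The three disjoint subwords
$\xi_{(\tau_i,\tau_L]}$, $w$ and $\xi_{(\tau_{L+e+1},\tau_j]}$ account for all
but one of the $\UL$ ends of $\xi_{(\tau_i,\tau_j]}$. Since $e\ge L$,
\eqref{subadd}--\eqref{key2} give
\[
x(i,j)\le\Sigma(0,N)+\sum_{s\ne\UL}\Sigma_s+\Sigma(2N,4N)+1.
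\]
The sums on the right contain $7N/2$ copies of $Z_k$ in total.

Eight sums $\Sigma(p,q)$ and $\Sigma_s$ appear in these bounds, and each consists
of at most $4N$ independent copies of $Z_k$. Let $R$ be the sum of their absolute
deviations from their means. Then $\|R\|_2\le16\sqrt N\,z_k$. As $\E Z_k\le z_k$,
the bounds combine to give
\[
Z_{4L}\le N\bigl(4-\tfrac12\mathbf 1_G\bigr)z_k+1+R.
\]
We have $\|4-\frac12\mathbf 1_G\|_2\le4(1-2\eps)$ for some $\eps>0$ depending only
on $p_0$. Since $z_k\ge1$, we can fix $N$ so large that, for every $k\ge1$,
\[
z_{4Nk}\le\bigl(4N(1-2\eps)+1+16\sqrt N\bigr)z_k\le4N(1-\eps)z_k.
\]
Iterating from $k=1$, and using that $z_k$ is non-decreasing, proves the result.
\end{proof}

\subsection{Some lemmas}

The following three facts are standard. The last one is the elementary fact
behind Pitman's $2M-X$ theorem \cite{Pitman}.

\begin{lemma}\label{Ladd}
If $|a_{m+m'}-a_m-a_{m'}|\le C(m+m')^\theta$ for all $m,m'\ge1$, where
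$\theta<1$, then $a_m=am+O(m^\theta)$ for some $a\in\mathbb R$.
\end{lemma}

\begin{proof}
Taking $m=m'$ and summing a geometric series shows that
$b_m:=\lim_j2^{-j}a_{2^jm}$ exists and that $b_m-a_m=O(m^\theta)$. The hypothesis,
applied to $2^jm$ and $2^jm'$, gives $b_{m+m'}=b_m+b_{m'}$. Hence $b_m=mb_1$.
\end{proof}

\begin{lemma}\label{Lstop}
Let $B_1,B_2,\dots$ be i.i.d., and let $Y_r=y(B_r)$ with $|y|\le K$. Let $q\ge0$
be a bounded random integer such that $\{q\ge r\}$ is determined by
$B_1,\dots,B_r$ for each $r$. Then
\[
\Bigl\|\sum_{r\le q}Y_r-q\E Y_1\Bigr\|_2\le K\bigl(\sqrt{\E q+1}+2\bigr).
\]
\end{lemma}

\begin{proof}
The variables $\mathbf 1_{\{q\ge r-1\}}(Y_r-\E Y_1)$, $r\ge1$, are orthogonal. Their
sum thus has second moment at most $K^2(\E q+1)$. It differs from the sum in the
statement by the term $r=q+1$, whose absolute value is at most $2K$.
\end{proof}

\begin{lemma}\label{Lpattern}
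Given the pattern of a uniform word, $H^+$ and $H^-$ are independent, and $H^\pm$
is uniform on $\{-U^\pm,-U^\pm+2,\dots,U^\pm\}$.
\end{lemma}

\begin{proof}
Fix the upper arcs and suppose that they leave $d$ vertices unmatched. The
sequences $w^+$ with these arcs are obtained by placing $a$ closing brackets
followed by $d-a$ opening brackets on those vertices, where $0\le a\le d$. Then
$H^+=d-2a$. The lower brackets are chosen independently in the same way.
\end{proof}

\section{A first case: independent letters}\label{Sfree}

From now on $f$ is admissible. Let $F(w)$ be the sum of $f$ over the loops of a
word $w$; strands do not contribute.

\subsection{Loops across a cut}

The quantity $\Gamma(u,v):=F(uv)-F(u)-F(v)$ is the total weight of the loops of
$uv$ that meet both $u$ and $v$. There are at most $A^+(u,v)+A^-(u,v)$ such loops.

\begin{proposition}\label{Pcut}
There are constants $\beta^+,\beta^-\in\mathbb R$ and $\gamma\in(0,\frac18]$ such
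that, for independent uniform words $u$ and $v$ with $|u|+|v|\le m$,
\[
\bigl\|\Gamma(u,v)-\beta^+A^+(u,v)-\beta^-A^-(u,v)\bigr\|_2\le Cm^{1/2-\gamma}.
\]
\end{proposition}

\begin{proof}
Take $u=\xi_{(-m_1,0]}$ and $v=\xi_{(0,m_2]}$, and omit the arguments $u,v$. By
\eqref{UA} and \eqref{Utail}, $\|A^\pm\|_2\le C\sqrt m$. By linearity we may treat
the two terms in Definition~\ref{Dadm} separately.

Suppose first that $f=h$. A loop that meets both words and has half-length at
most $m^{1/4}$ has a vertex in $[1,2m^{1/4}]$. Hence
$|\Gamma|\le Cm^{1/4}+Cm^{-\alpha/4}(A^++A^-)$, and the claim holds with
$\beta^\pm=0$.

Suppose now that $f(S)=g(\bar S)$, where we may assume $|g|\le1$. Let
$\tau_0':=1$, and for $j\ge1$ let $\tau'_j$ be the largest $t\le0$ with
$H^+(\xi_{[t,0]})=j$. The upper arcs of $\xi$ over the point $1/2$ are
$a_j:=\{\tau'_j,\tau_j\}$, $j\ge1$, and those that belong to $uv$ are
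$a_1,\dots,a_{A^+}$.

Fix $k\ge1$ and divide these arcs into groups, the $r$-th group consisting of the
$a_j$ with $(r-1)k<j\le rk$. Put
\[
u_r:=\xi_{[\tau'_{rk},\tau'_{(r-1)k})},\qquad
v_r:=\xi_{(\tau_{(r-1)k},\tau_{rk}]}.
\]
The pairs $(u_r,v_r)$, considered up to translation of each word, are i.i.d., and
the reflection of $u_r$ has the law of $v_r$. The $r$-th group joins all the $\UR$
ends of $u_r$ to all the $\UL$ ends of $v_r$. Let $\cG_r^+$ be the graph formed by
$u_r$, $v_r$, their own arcs, and the $r$-th group. Let $V_r^+$ be the total
weight of the loops of $\cG_r^+$ that use an arc of the group, and put
\[
Y_r^+:=x_{\UR}(u_r)+x_{\UL}(v_r).
\]
The type of a loop does not depend on the distance between $u_r$ and $v_r$.
Hence $V^+_r$, like $Y_r^+$, is a fixed function of $(u_r,v_r)$. We have
$|V_r^+|\le k$ and $0\le Y_r^+\le2k$, and Proposition~\ref{Pkey} gives
$\E Y_r^+\le Ck^{1-\delta}$. We shall use the following observation.
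\begin{quote}
$(*)$ At most $Y_r^+$ components of $\cG_r^+$ use an arc of the group without
being loops.
\end{quote}
Indeed, such a component is a chain of strands of $u_r$ and $v_r$ linked by arcs
of the group. The first strand of the chain has exactly one end attached to the
group, so it is counted by $Y_r^+$.

Define $\cG_r^-$, $V_r^-$ and $Y_r^-$ in the same way from the lower arcs over
$1/2$, and put $q^\pm:=\lfloor A^\pm/k\rfloor$. For $r\le q^\pm$, the graph
$\cG_r^\pm$ is contained in $uv$. A loop counted by $V_r^\pm$ crosses the cut only
through arcs of its own group, so no loop is counted twice. Any other loop
contributing to $\Gamma$ either uses one of the fewer than $2k$ arcs over the cut
that are in no complete group, or contains a component as in $(*)$ with
$r\le q^\pm$. Distinct loops are disjoint, and therefore
\begin{equation}\label{cut1}
\Bigl|\Gamma-\sum_\pm\sum_{r\le q^\pm}V_r^\pm\Bigr|
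\le2k+\sum_\pm\sum_{r\le q^\pm}Y_r^\pm.
\end{equation}

The event $\{q^+\ge r\}$ says that $|u_1|+\dots+|u_r|\le m_1$ and
$|v_1|+\dots+|v_r|\le m_2$, and similarly for $q^-$. Thus Lemma~\ref{Lstop} applies
to each of the four sums in \eqref{cut1}. Put $\beta_k^\pm:=k^{-1}\E V_1^\pm$. Using
$\|q^\pm\|_2\le C\sqrt m/k$ and $|kq^\pm-A^\pm|<k$, we obtain
\begin{equation}\label{cut2}
\bigl\|\Gamma-\beta_k^+A^+-\beta_k^-A^-\bigr\|_2
\le C\bigl(k+k^{1/2}m^{1/4}+k^{-\delta}m^{1/2}\bigr).
\end{equation}

It remains to remove the dependence of $\beta_k^\pm$ on $k$. The graph $\cG_1^\pm$
for group size $2k$ contains the graphs $\cG_1^\pm$ and $\cG_2^\pm$ for group size
$k$. Each of its loops across the cut is a loop of one of these two graphs, or
contains a component as in $(*)$. Taking expectations gives
\[
|2k\beta_{2k}^\pm-2k\beta_k^\pm|\le2\E Y_1^\pm\le Ck^{1-\delta}.
\]
Hence, along powers of $2$, $\beta_k^\pm$ has a limit $\beta^\pm$, and
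$|\beta_k^\pm-\beta^\pm|\le Ck^{-\delta}$. Take for $k$ the largest power of $2$
not exceeding $m^{1/4}$ in \eqref{cut2}. The proposition follows, with
$\gamma=\min(\delta,\alpha)/4$.
\end{proof}

Proposition~\ref{Pcut} suggests giving each end half the weight of an arc across a
cut. We define
\begin{equation}\label{Phi}
\Phi(w):=F(w)+\tfrac12\beta^+U^+(w)+\tfrac12\beta^-U^-(w).
\end{equation}
This is a function of the pattern of $w$, it equals $F(w)$ if $w$ is closed, and
$|\Phi(w)|\le C|w|$. By \eqref{UA},
\[
D(u,v):=\Phi(uv)-\Phi(u)-\Phi(v)=\Gamma(u,v)-\beta^+A^+(u,v)-\beta^-A^-(u,v).
\]
So there is a constant $C_0>0$ such that, for all words,
\begin{equation}\label{Ddet}
|D(u,v)|\le C_0\min\bigl(U(u),U(v)\bigr),
\end{equation}
while for independent uniform words
\begin{equation}\label{DL2}
\|D(u,v)\|_2\le C(|u|+|v|)^{1/2-\gamma}.
\end{equation}

\subsection{Mean, variance and tails}

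Write $\Phi_m:=\Phi(\xi_{[m]})$ and $J:=\lceil\log_2m\rceil$. For $0\le j\le J$,
let $\cP_j$ be the partition of $[m]$ into consecutive intervals of length $2^j$,
the last one possibly shorter. It has at most $3m/2^j$ parts. Put
\[
T_j:=\sum_{I\in\cP_j}\bigl(\Phi(\xi_I)-\E\Phi(\xi_I)\bigr).
\]
All words of length $1$ have the same pattern, so $T_0=0$. Also
$T_J=\Phi_m-\E\Phi_m$. The difference $T_j-T_{j-1}$ is a sum of at most $3m/2^j$
independent terms $D(u,v)-\E D(u,v)$, in each of which $|u|,|v|\le2^{j-1}$. By
\eqref{DL2}, $\|T_j-T_{j-1}\|_2\le C\sqrt m\,2^{-\gamma j}$, and hence
\begin{equation}\label{TJ}
\|T_J-T_j\|_2\le C\sqrt m\,2^{-\gamma j}\qquad(0\le j\le J).
\end{equation}

\begin{lemma}\label{Lmom}
There are $\mu_*\in\mathbb R$ and $\sigma_*\ge0$ such that
\[
\E\Phi_m=\mu_*m+O(m^{1/2-\gamma}),\qquad \Var\Phi_m=\sigma_*^2m+O(m^{1-\gamma}).
\]
If $f$ is not identically zero, then $\sigma_*>0$.
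\end{lemma}

\begin{proof}
The first estimate follows from \eqref{DL2} and Lemma~\ref{Ladd}. The case $j=0$ of
\eqref{TJ} gives $\Var\Phi_m\le Cm$. Together with \eqref{DL2} and the
Cauchy--Schwarz inequality, this yields
\[
|\Var\Phi_{m+m'}-\Var\Phi_m-\Var\Phi_{m'}|\le C(m+m')^{1-\gamma},
\]
and Lemma~\ref{Ladd} applies again.

For the last claim, divide $[2kq]$ into $q$ intervals of length $2k$. Condition on
which of them carry a closed word, and on the letters in all the others. The
closed subwords are then independent copies of $M_k$. Replacing one closed subword
by another does not change any arc outside it. Thus $\Phi_{2kq}$ is conditionally
a constant plus a sum of independent copies of $X_{f,k}$, and
\[
\Var\Phi_{2kq}\ge q\,\Cat_k^2\,16^{-k}\Var X_{f,k}.
\]
Consequently, if $\sigma_*=0$, then for each $k$ the function $F$ is constant on
the meandric systems of size $k$. Let $S_0$ be the shape of half-length $1$.
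Placing $k$ copies of $S_0$ side by side shows that the constant is $kf(S_0)$. There
are meanders of every size and $f$ is bounded, so $f(S_0)=0$. Hence $F$ vanishes on
all closed words. Finally, any shape $S$ becomes a closed word when the gaps in its
support are filled with copies of $S_0$, and so $f(S)=0$.
\end{proof}

Put $Q(w):=\bigl|\Phi(w)-\mu_*|w|\bigr|+C_0U(w)$. Repeated use of \eqref{Ddet} shows
that, for any words $w^{(1)},\dots,w^{(q)}$ with concatenation $w$,
\begin{equation}\label{Qsub}
\bigl|\Phi(w)-\mu_*|w|\bigr|\le Q(w^{(1)})+\dots+Q(w^{(q)}).
\end{equation}

\begin{lemma}\label{Ltail}
For all $m\ge1$ and $x\ge0$, we have
$\P\bigl(Q(\xi_{[m]})\ge x\sqrt m\bigr)\le Ce^{-cx^2}$.
\end{lemma}

\begin{proof}
We first prove an exponential bound. Let $\zeta$ be one of the independent terms of
$T_j-T_{j-1}$, divided by $2^{j/2}$. Then $\|\zeta\|_2\le C2^{-\gamma j}$ by
\eqref{DL2}, and $\|\zeta e^{|\zeta|}\|_2\le C$ by \eqref{Ddet} and \eqref{Utail}.
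Since $e^x\le1+x+x^2e^{|x|}$, we get for $|t|\le1$
\[
\E e^{t\zeta}\le1+t^2\|\zeta\|_2\|\zeta e^{|\zeta|}\|_2\le\exp(Ct^22^{-\gamma j}).
\]
Multiplying over the terms gives
\[
\E\exp\bigl(\lambda(T_j-T_{j-1})/\sqrt m\bigr)\le\exp(C\lambda^22^{-\gamma j}),
\qquad|\lambda|\le\sqrt{m/2^j}.
\]
With $\lambda_j:=\min(2^{\gamma j/2},\sqrt{m/2^j})$, it follows that
$\E\exp(\lambda_j|T_j-T_{j-1}|/\sqrt m)\le C$. Moreover
$\sum_{j=1}^J\lambda_j^{-1}\le C$. Convexity of the exponential, with weights
proportional to $\lambda_j^{-1}$, now gives $\E\exp(c|T_J|/\sqrt m)\le C$. By
Lemma~\ref{Lmom} and \eqref{Utail}, there are therefore $c_1,C_1>0$ with
\begin{equation}\label{Qexp}
\E\exp\bigl(c_1Q(\xi_{[m]})/\sqrt m\bigr)\le C_1\qquad(m\ge1).
\end{equation}

Now let $1\le q\le m$, and divide $[m]$ into $q$ intervals of length at most
$b:=2m/q$. By \eqref{Qsub}, \eqref{Qexp}, independence and Markov's inequality,
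\[
\P\bigl(|\Phi_m-\mu_*m|>K\sqrt{2qm}\bigr)
=\P\bigl(|\Phi_m-\mu_*m|>Kq\sqrt b\bigr)\le C_1^qe^{-c_1Kq}\le e^{-q}
\]
for a large constant $K$. If $q>m$ and $K$ is large, the first probability is zero,
because $|\Phi_m-\mu_*m|\le Cm$. Thus $(\Phi_m-\mu_*m)/\sqrt m$ has Gaussian tails
uniformly in $m$, and \eqref{Utail} completes the proof.
\end{proof}

\subsection{The characteristic function}

For $t\in\mathbb R$ and $y\in\mathbb R^2$, define
\[
\Psi_m(t,y):=\E\exp\Bigl(\frac{\ii}{\sqrt m}
\bigl(t(\Phi_m-\mu_*m)+y\cdot H(\xi_{[m]})\bigr)\Bigr).
\]

\begin{proposition}\label{Pchar}
For all $m\ge1$, $t\in\mathbb R$ and $y\in\mathbb R^2$,
\[
\bigl|\Psi_m(t,y)-e^{-(\sigma_*^2t^2+|y|^2)/2}\bigr|\le Cm^{-\gamma/2}(1+|t|+|y|)^3.
\]
\end{proposition}

\begin{proof}
Let $b=2^j$ be the largest power of $2$ not exceeding $\sqrt m$. By \eqref{TJ} and
Lemma~\ref{Lmom}, replacing $\Phi_m-\mu_*m$ by $T_j$ changes $\Psi_m$ by at most
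$C|t|m^{-\gamma/2}$. The exponent then becomes $\ii\sum_{I\in\cP_j}\zeta_I$, where
the variables
\[
\zeta_I:=m^{-1/2}\bigl(t(\Phi(\xi_I)-\E\Phi(\xi_I))+y\cdot H(\xi_I)\bigr)
\]
are independent and centred. As $\Phi$ depends only on the pattern,
Lemma~\ref{Lpattern} shows that $\Phi(\xi_I)$, $H^+(\xi_I)$ and $H^-(\xi_I)$ are
uncorrelated. Lemmas~\ref{Lmom} and \ref{Ltail} thus give
\[
\sum_I\E\zeta_I^2=\sigma_*^2t^2+|y|^2+O(t^2b^{-\gamma}),\qquad
\sum_I\E|\zeta_I|^3\le C(|t|+|y|)^3\sqrt{b/m}.
\]
By Taylor's formula, $|\E e^{\ii\zeta_I}-e^{-\E\zeta_I^2/2}|\le C\E|\zeta_I|^3$. The
errors add up when we multiply over $I$, and the result follows because
$\sqrt{b/m}\le m^{-1/4}\le m^{-\gamma/2}$.
\end{proof}

\section{Extension to uniform meandric systems}\label{Sunif}

Let $\omega$ be the closed word on $[2n]$ that encodes $M_n$, so that
$X_{f,n}=\Phi(\omega)$.

\subsection{A transfer formula}

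Patterns of subwords of $\omega$ can be described exactly in terms of independent
letters. For $1\le m<2n$ and $r:=2n-m$, define a measure on $[0,\pi/2]$ by
\[
\nu(d\theta):=\frac{4^{n+1}}{\pi\Cat_n}\cos^r\theta\,\sin^2\theta\,d\theta.
\]
Since $4^n/\Cat_n\le Cn^{3/2}$, $\cos\theta\le e^{-\theta^2/2}$ and
$\sin\theta\le\theta$, we have
\begin{equation}\label{nu}
\int\nu(d\theta)\le C(n/r)^{3/2},\qquad
\int(\sqrt m\,\theta)^3\,\nu(d\theta)\le C(n/r)^{3}.
\end{equation}

\begin{lemma}\label{Ltrans}
Let $I$ consist of the first $m$ or the last $m$ points of $[2n]$, and let $\phi$ be
a function of the pattern of a word of length $m$. Then, with
$\theta=(\theta^+,\theta^-)$,
\begin{equation}\label{trans}
\E\phi(\omega_I)=\iint\E\bigl[\phi(\xi_{[m]})\,e^{\ii\theta\cdot H(\xi_{[m]})}\bigr]
\,\nu(d\theta^+)\,\nu(d\theta^-).
\end{equation}
In particular, if $\phi\ge0$ and $m\le n$, then
\begin{equation}\label{dom}
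\E\phi(\omega_I)\le C\E\phi(\xi_{[m]}).
\end{equation}
\end{lemma}

\begin{proof}
Reflection preserves the laws of $\omega$ and of $\xi_{[m]}$, so the two choices of $I$
give patterns that are reflections of each other in law. By Lemma~\ref{Lpattern}, the
right side of \eqref{trans} is unchanged when $\phi$ is composed with the reflection.
We may thus take $I=[m]$.

Fix a possible set of upper arcs on $[m]$, with $d$ unmatched vertices; note that
$d\equiv r\pmod2$. Its probability for $\xi_{[m]}$ is $(d+1)2^{-m}$. In
$\omega_{[m]}$ all ends are opening brackets, so its probability there is
$B(r,d)/\Cat_n$, where $B(r,d)$ counts the non-negative paths from $d$ to $0$ with $r$
steps $\pm1$. We have the classical formula
\[
B(r,d)=\frac2\pi\int_0^\pi(2\cos\theta)^r\sin((d+1)\theta)\sin\theta\,d\theta.
\]
Indeed, both sides equal $\mathbf 1_{\{d=0\}}$ for $r=0$, and both satisfy
$B(r+1,d)=B(r,d-1)+B(r,d+1)$ with $B(r,-1)=0$. The integrand is symmetric about
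$\pi/2$ when $d\equiv r\pmod 2$. So the ratio of the two probabilities is
\[
\frac{2^mB(r,d)}{(d+1)\Cat_n}=\int\frac{\sin((d+1)\theta)}{(d+1)\sin\theta}\,\nu(d\theta).
\]
The last integrand is the characteristic function of the uniform law on
$\{-d,-d+2,\dots,d\}$. The upper and lower arcs are independent in both models, so
\eqref{trans} follows from Lemma~\ref{Lpattern}. Finally, \eqref{dom} follows from
\eqref{trans} and \eqref{nu}, since $r\ge n$ in that case.
\end{proof}

\subsection{Weighted counts}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Put $\mu_f:=2\mu_*$ and $\sigma_f:=\sqrt2\,\sigma_*$, which is positive by
Lemma~\ref{Lmom}. Then $W_n=(\Phi(\omega)-2\mu_*n)/(\sigma_*\sqrt{2n})$.

(ii): Write $\omega=uv$ with $|u|=|v|=n$. By \eqref{Qsub},
$|\Phi(\omega)-2\mu_*n|\le Q(u)+Q(v)$. Since $Q$ depends only on the pattern, the
claim follows from \eqref{dom} and Lemma~\ref{Ltail}.

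(i): Now write $\omega=uv$ with $|v|=r:=\lceil n^{1-\gamma/10}\rceil\le n$ and
$|u|=m:=2n-r$. Put $W':=(\Phi(u)-\mu_*m)/(\sigma_*\sqrt{2n})$. By \eqref{Ddet},
\eqref{dom} applied to $v$, and Lemma~\ref{Ltail},
\begin{equation}\label{WW}
\E|W_n-W'|\le Cn^{-1/2}\E Q(v)\le C\sqrt{r/n}.
\end{equation}
Let $t':=t\sigma_*^{-1}\sqrt{m/(2n)}$. Applying \eqref{trans} to $\phi=e^{\ii tW'}$
and to $\phi=1$ gives
\[
\E e^{\ii tW'}-e^{-\sigma_*^2t'^2/2}
=\iint\Bigl(\Psi_m(t',\sqrt m\,\theta)-e^{-\sigma_*^2t'^2/2}\Psi_m(0,\sqrt m\,\theta)\Bigr)
\nu(d\theta^+)\,\nu(d\theta^-).
\]
By Proposition~\ref{Pchar}, the integrand is at most
$Cn^{-\gamma/2}(1+|t|+\sqrt m\,|\theta|)^3$ in absolute value. By \eqref{nu}, the
integral is then at most $Cn^{-\gamma/2}(n/r)^{9/2}(1+|t|)^3$. Also
$\sigma_*^2t'^2=t^2(1-r/(2n))$. Combining this with \eqref{WW} and the choice of $r$,
we obtain
\[
\Delta(t):=\bigl|\E e^{\ii tW_n}-e^{-t^2/2}\bigr|\le C\rho\,(1+|t|)^3,
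\qquad\rho:=n^{-\gamma/20}.
\]
In addition $\Delta(t)\le C|t|$, because $\E|W_n|\le C$ by (ii). Esseen's smoothing
inequality \cite[Section XVI.3]{Feller} states that, for every $T>0$,
\[
\sup_x|\P(W_n\le x)-\P(\cN\le x)|\le\frac1\pi\int_{-T}^T\frac{\Delta(t)}{|t|}\,dt+\frac CT.
\]
Take $T=\rho^{-1/4}$, and use the second bound on $\Delta$ for $|t|\le\rho$ and the
first one elsewhere. The right side is $O(\rho^{1/4})=O(n^{-\gamma/80})$.

(iii): The geometric mean of the bounds in (i) and (ii) gives
\[
|\P(W_n\le x)-\P(\cN\le x)|\le Cn^{-\gamma/160}e^{-cx^2}.
\]
Integrating against $p|x|^{p-1}\,dx$ proves (iii). All three claims hold with
$\eta=\gamma/160$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cmulti}]
By Theorem~\ref{Tmain}(iii), $\mu_f=\lim\E X_{f,n}/n$ and
$\sigma_f^2=\lim\Var X_{f,n}/n$. Hence $f\mapsto\mu_f$ is linear, and
$f\mapsto\sigma_f^2$ (with $\sigma_0:=0$) is a quadratic form on the admissible
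functions, which is positive definite. Apply Theorem~\ref{Tmain}(i) to the linear
combinations of $f_1,\dots,f_d$ and use the Cram\'er--Wold device.
\end{proof}

\begin{remark}
Let $f$ be the indicator of the shape $S_0$ of half-length $1$. Then $\beta^\pm=0$,
and $\Phi_m$ counts the $i<m$ with $\xi_i=(1,1)$ and $\xi_{i+1}=(-1,-1)$. These events
have probability $p=1/16$. Consecutive ones are incompatible and the others are
independent, so $\sigma_*^2=p-3p^2=13/256$. We recover the values $\mu_f=1/8$ and
$\sigma_f^2=13/128$ found in \cite{JT}.
\end{remark}

\subsection{The total number of components}

For the local limit theorem we extract a binomial part from $X_n$. This is a
well-known device, see Davis and McDonald \cite{DM}; a similar resampling of small
components is used for seaweed meanders in \cite{Lu}.

\begin{proof}[Proof of Theorem~\ref{T1}]
Apply Theorem~\ref{Tmain} with $f=1$, and put $\sigma:=\sigma_f$. The law of large
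numbers of \cite{FT} identifies $\mu_f$ with $\kappa$, and \eqref{t1a} follows.

Consider the intervals $(4j-4,4j]$ with $1\le j\le n/4$, and let $N$ be the number of
them on which $\omega$ is closed. This is a function of the pattern of
$\omega_{[n]}$. For independent letters it would be binomial with parameters
$\lfloor n/4\rfloor$ and $1/64$. Hence, by \eqref{dom} and Chernoff's bound,
$\P(N<n/300)\le Ce^{-cn}$.

Condition on which of these intervals are closed, and on all letters outside the
closed ones. The closed subwords are then independent and uniform among the four
meandric systems of size $2$. Two of these systems have one component, and the other
two have two. So $X_n$ is conditionally a constant plus a $\mathrm{Bin}(N,1/2)$
variable. By Fourier inversion, consecutive point probabilities of this variable
differ by at most
\[
\frac1{2\pi}\int_{-\pi}^\pi|1-e^{\ii t}|\cos^N(t/2)\,dt\le\frac C{N+1}.
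\]
It follows that $|\P(X_n=k+1)-\P(X_n=k)|\le C/n$ for all $k$.

Let $b\ge1$ be an integer and $x:=(k-\kappa n)/(\sigma\sqrt n)$. The last bound and
Theorem~\ref{Tmain}(i) give, uniformly in $k$ and $b$,
\[
\P(X_n=k)=\frac1b\,\P(k<X_n\le k+b)+O\Bigl(\frac bn\Bigr)
=\frac{e^{-x^2/2}}{\sigma\sqrt{2\pi n}}+O\Bigl(\frac bn+\frac{n^{-\eta}}b\Bigr).
\]
Taking $b=\lceil n^{(1-\eta)/2}\rceil$ proves \eqref{t1b}, with $\eta/2$ in place of
$\eta$.
\end{proof}

\section{Open problems}

We close with some questions that our method leaves unanswered.

\begin{enumerate}
\item Our exponent $\eta$ is very small. Is the Kolmogorov distance between the law of
$(X_n-\E X_n)/\sqrt{\Var X_n}$ and the normal law $O(n^{-1/2})$? What is the order of
$\E X_n-\kappa n$?

\item What is the true order of $Z_k$? Proposition~\ref{Pkey} concerns paths that start
on the boundary of a word. It does not decide whether the infinite system $\xi$ has an
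infinite component, a question raised in \cite{CKST}.

\item Does Theorem~\ref{T1} extend to the simply generated meandric systems of
\cite{Kargin}? Both the independence of the letters and Lemma~\ref{Ltrans} are special
to the uniform case.
\end{enumerate}

\end{document}
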